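\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Bis}{Bis}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title{A sharp gap theorem for the complex geometry of bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

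\begin{abstract}
We prove that a smoothly bounded domain is strongly pseudoconvex if and only if it has a complete K\"ahler metric whose holomorphic sectional curvature is negative and strictly $3/4$-pinched outside a compact set. Neither convexity nor finite type is assumed. The constant $3/4$ is optimal in every dimension, and we also find the optimal constant for each H\"older class of boundaries.

The same argument gives a gap theorem for the squeezing function with a constant independent of the dimension, and a sharp bound for the D'Angelo type in terms of bisectional curvature. We also prove, in $\Cb^2$, the conjecture of Bracci, Gaussier, and Zimmer characterizing finite type by curvature.
\end{abstract}

\maketitle

\section{Introduction}

Zimmer~\cite{Z18} discovered that a smoothly bounded convex domain must be strongly pseudoconvex as soon as its complex geometry near the boundary is close enough to that of the ball. His proof uses a compactness theorem for convex domains, and so it leaves the following open.

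\begin{question}
Does the gap persist without convexity? If so, how large is it?
\end{question}

We show that it persists, and for the curvature of K\"ahler metrics we compute it exactly. The applications are stated first. They rest on one estimate for the Kobayashi metric, Theorem~\ref{thm:general}.

Throughout, $d\ge2$ and metrics called K\"ahler are smooth. For $2<r\le4$ write $r=j+\alpha$ with $j\in\{2,3\}$ and $0<\alpha\le1$. A boundary is \emph{of class $\Cc^r$} if it is $C^{j,\alpha}$. In particular $C^\infty$ boundaries are of class $\Cc^4$.

\subsection{Holomorphic sectional curvature}

Let $H_g$ and $\Bis_g$ be the holomorphic sectional and bisectional curvatures of a K\"ahler metric $g$. On a bounded strongly pseudoconvex domain with $C^2$ boundary, the holomorphic sectional curvature of the Bergman metric tends to $-4/(d+1)$ at the boundary~\cite{K78,KY96}. After~\cite{Z18,Z19}, the best converse with a gap was the following.

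\begin{theorem}[Bracci--Gaussier--Zimmer~\cite{BGZ}]
There is $\epsilon=\epsilon(d,\alpha)>0$ such that a bounded convex domain in $\Cb^d$ with $C^{2,\alpha}$ boundary is strongly pseudoconvex whenever it has a complete K\"ahler metric with $|H_g+1|\le\epsilon$ outside a compact set.
\end{theorem}

These authors asked whether convexity can be dropped, at least when $H_g$ has a negative limit at the boundary. Liu, Pu, and Wang~\cite{LPW} answered this for pseudoconvex domains of finite type in $\Cb^2$. Our main result answers it in general, with the best constant.

\begin{theorem}[see Section~\ref{sec:kahler}]\label{thm:main}
Let $2<r\le4$.
\begin{enumerate}
\item Suppose $\Omega\subset\Cb^d$ is a bounded domain with boundary of class $\Cc^r$, and $g$ is a complete K\"ahler metric on $\Omega$ with
\[
-1\le H_g\le-\lambda\quad\text{outside a compact set, where}\quad \lambda>\frac12+\frac1r.
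\]
Then $\Omega$ is strongly pseudoconvex.
\item In every dimension $d\ge 2$ this is false for $\lambda=\frac12+\frac1r$, even for convex domains and, when $r=4$, for real analytic ones.
\end{enumerate}
In particular, for $C^\infty$ boundaries the threshold is exactly $3/4$.
\end{theorem}

The Bergman metric $b_\Omega$ of a bounded pseudoconvex domain with $C^1$ boundary is complete~\cite{O81}. Applying the theorem to a multiple of it gives:

\begin{corollary}\label{cor:bergman}
Suppose $\Omega\subset\Cb^d$ is a bounded pseudoconvex domain with boundary of class $\Cc^r$ and $\epsilon<\frac{r-2}{3r+2}\cdot\frac4{d+1}$. If $|H_{b_\Omega}+\frac4{d+1}|\le\epsilon$ outside a compact set, then $\Omega$ is strongly pseudoconvex.
\end{corollary}

\subsection{The squeezing function}

The \emph{squeezing function} $s_\Omega(z)$ is the supremum of the $s$ for which some injective holomorphic $f:\Omega\to\Bb$ has $f(z)=0$ and $s\Bb\subset f(\Omega)$. The \emph{Fridman invariant} $h_\Omega(z)$ is the supremum of $\tanh R$ over the $R$ for which some injective holomorphic $\phi:\Bb\to\Omega$ has $\phi(0)=z$ and covers the open Kobayashi ball of radius $R$ about $z$. The Schwarz lemma gives $s_\Omega\le h_\Omega$; see~\cite{NV}.

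A gap theorem for $s_\Omega$ is known for convex $C^{2,\alpha}$ domains, with a constant depending on $d$ and $\alpha$~\cite{Z18,Z19}. It fails for $C^2$ boundaries~\cite{FW}. Recently Qin~\cite{Q} settled a question of Forn{\ae}ss: a $C^{2,\alpha}$ boundary point of a bounded pseudoconvex domain is strongly pseudoconvex if $s_\Omega\to1$ along its normal. His hypothesis concerns only one normal line, but his theorem gives no gap.

\begin{theorem}[see Section~\ref{sec:squeezing}]\label{thm:squeezing}
For each $\alpha\in(0,1]$ there is $\epsilon=\epsilon(\alpha)>0$, independent of $d$, with the following property. If $\Omega\subset\Cb^d$ is a bounded domain with $C^{2,\alpha}$ boundary and $h_\Omega\ge1-\epsilon$ outside a compact set, then $\Omega$ is strongly pseudoconvex. The same holds with $s_\Omega$ in place of $h_\Omega$.
\end{theorem}

This contains the general theorems of~\cite{Z18} on intrinsic functions (Remark~\ref{rmk:intrinsic}). We do not determine the best constants in Corollary~\ref{cor:bergman} and Theorem~\ref{thm:squeezing}.

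\subsection{Bisectional curvature and finite type}

It is conjectured in~\cite{BGZ} that a smoothly bounded pseudoconvex domain has finite type if and only if it has a complete K\"ahler metric with negatively pinched bisectional curvature near the boundary. For convex domains it is shown there that such a metric forces finite type. We prove this for all domains, with a sharp bound.

\begin{theorem}[see Section~\ref{sec:kahler}]\label{thm:type}
Suppose $\Omega\subset\Cb^d$ is a bounded domain with $C^{2,\alpha}$ boundary and $g$ is a complete K\"ahler metric with $H_g\ge-1$ and $\Bis_g\le-b<0$ outside a compact set. Then for each $\gamma<b$ there is $c>0$ with
\[
k_\Omega(z;v)\ge c\,\delta(z)^{-\gamma}|v|\qquad(z\in\Omega,\ v\in\Cb^d).
\]
If $\partial\Omega$ is $C^\infty$, then its D'Angelo type is at most $1/b$. Every even type occurs with equality.
\end{theorem}

In dimension two we also prove the converse.

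\begin{theorem}[see Section~\ref{sec:C2}]\label{thm:C2}
A bounded domain $\Omega\subset\Cb^2$ with $C^\infty$ boundary is pseudoconvex of finite type if and only if it has a complete K\"ahler metric with negatively pinched bisectional curvature outside a compact set. In that case it has one which is negatively pinched everywhere.
\end{theorem}

For $d\ge3$ finite type is not sufficient. This is essentially known~\cite{FR,BG,Ba}, and Remark~\ref{rmk:C3} recalls why. So both implications of the conjecture are now decided in every dimension.

\subsection{The general theorem}

To treat K\"ahler metrics and the Kobayashi metric together, we isolate the properties that the proof uses. A \emph{complete Finsler metric} on $\Omega$ will mean a continuous function $F(z;v)$, positive for $v\ne0$, with $F(z;\zeta v)=|\zeta|F(z;v)$ for $\zeta\in\Cb$, whose closed balls $B_F(z;s)$ are compact. Put
\[
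G(s)=\log\coth(s/2).
\]

\begin{definition}\label{def:pinched}
Let $b>0$ and $L\ge3$. A complete Finsler metric $F$ on a bounded domain $\Omega$ is \emph{$(b,L)$-pinched} if there are $C\ge1$ and a set $W\subset\Omega$ with compact complement such that:
\begin{enumerate}
\item[(P1)] $C^{-1}k_\Omega\le F\le Ck_\Omega$ and $F(z;v+w)\le CF(z;v)+CF(z;w)$.
\item[(P2)] If $D\subset\Cb$ is a domain and $\psi:D\to W$, $V:D\to\Cb^d\setminus\{0\}$ are holomorphic, then some subharmonic $U$ on $D$ satisfies $|U-\log F(\psi;V)|\le C$ and, as distributions, $\Delta U\ge bF(\psi;\psi')^2$.
\item[(P3)] If $z\in W$, $0<s_0\le s\le2L$, and $u>0$ is $C^2$ and plurisuperharmonic near $B_F(z;3s/2)$, then
\[
\min_{B_F(z;s)}u\ \ge\ \frac{G(s+s/L)-G(3s/2)}{G(s_0)}\,\min_{B_F(z;s_0)}u.
\]
\end{enumerate}
\end{definition}

Here (P2) stands in for $\Bis\le-b$ and (P3) for $H\ge-1$. By (P1), $\Omega$ is Kobayashi complete, hence pseudoconvex. Define
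\[
\mu_L=L\Big/\log\frac{G(L)}{G(2L+2)-G(3L)}.
\]
Since $G(s)\sim2e^{-s}$, we have $\mu_L\to1$ as $L\to\infty$.

\begin{theorem}[see Section~\ref{sec:general}]\label{thm:general}
Suppose $\Omega\subset\Cb^d$ is a bounded domain with $C^{2,\alpha}$ boundary which has a $(b,L)$-pinched metric. Then for each $\gamma<b\mu_L^2$ there is $c>0$ with $k_\Omega(z;v)\ge c\,\delta(z)^{-\gamma}|v|$ on $\Omega\times\Cb^d$.
\end{theorem}

\subsection{Outline of proof}

Let $n$ be the inward normal at $\xi\in\partial\Omega$, and let $U(w)$ be the logarithm of the length of a holomorphic vector field at $\xi+wn$. Local Diederich--Forn{\ae}ss functions and (P3) show that the length of $n$ is, on average, at least about $1/\Real w$. By (P2), $\Delta U$ is then on average at least about $b/(\Real w)^2$. If $U$ depended only on $\Real w$, two integrations would give $U\gtrsim b\log(1/\Real w)$, which is the theorem.

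The main step is a substitute for this translation invariance. We push analytic discs in the normal direction, and find that a suitably twisted vector field becomes at most boundedly longer (Proposition~\ref{prop:translate}).

Reading the shape of the boundary from growth rates along normal lines is an idea of Zimmer~\cite{Z19}. Qin~\cite{Q} also uses normal translations and holomorphic multiples of the conormal, in a limiting argument with the Bergman kernel. Our twisting is a quantitative form of the fact that the argument of the normal is harmonic along discs in a pseudoconvex boundary; compare~\cite{BF}. The $\log\log$ loss in Section~\ref{sec:general} is of the kind familiar from~\cite{DO}.

\subsection{Notations}
\begin{enumerate}
\item $\Db$ and $\Bb$ are the unit disc and ball, and $\Bb(z;s)$ is an open Euclidean ball.
\item $k_\Omega$ and $K_\Omega$ are the Kobayashi metric and distance, with $k_\Db(0;1)=1$. The metric $2k_\Bb$ is K\"ahler, with $H=-1$ and $\Bis\le-1/2$.
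\item $\delta$ is the Euclidean distance to $\partial\Omega$, and $n_\xi$ is the inward unit normal at $\xi$. The signed distance $\rho$ equals $-\delta$ in $\Omega$; near $\partial\Omega$ it is as regular as $\partial\Omega$.
\item $\partial u(X)=\sum u_{z_j}X_j$ and $\Lc u(X)=\sum u_{z_j\bar z_k}X_j\bar X_k$.
\item Positive constants $c,C$ may change from line to line. They never depend on the points, vectors, or scales under consideration.
\end{enumerate}

\section{The boundary of a pseudoconvex domain}

In this section $\Omega$ is bounded and pseudoconvex, with boundary of class $\Cc^r$. Since $-\log\delta$ is plurisubharmonic, $\Lc\rho(X)\ge0$ whenever $\partial\rho(X)=0$ at a point of $\overline\Omega$ near $\partial\Omega$. Hence at such points
\begin{equation}\label{eq:levi}
\Lc\rho(X)\ge-C|X|\,|\partial\rho(X)|\qquad(X\in\Cb^d).
\end{equation}

\subsection{Local exhaustions} The following is due to Diederich and Forn{\ae}ss~\cite{DF77}.

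\begin{lemma}\label{lem:DF}
For $\eta\in(0,1)$ there is $r_\eta>0$ such that, for each $\xi\in\partial\Omega$, some $C^2$ plurisuperharmonic function $u$ on $\Omega\cap\Bb(\xi;r_\eta)$ satisfies $c\delta^\eta\le u\le C\delta^\eta$.
\end{lemma}

\begin{proof}
Let $\varphi=s^2-|z-\xi|^2$ and $u=\delta^\eta\varphi^{1-\eta}$ on $\Omega\cap\Bb(\xi;s)$. For $|X|=1$ put $x=\partial\delta(X)/\delta$ and $y=\partial\varphi(X)/\varphi$. By~\eqref{eq:levi} and $|y|\le s/\varphi$,
\begin{align*}
\frac{\Lc u(X)}u&=\eta\frac{\Lc\delta(X)}\delta-\frac{1-\eta}\varphi-\eta(1-\eta)|x-y|^2\\
&\le C|x-y|-\eta(1-\eta)|x-y|^2+\frac{Cs-(1-\eta)}\varphi.
\end{align*}
As $\varphi\le s^2$, this is negative for small $s$. Take $r_\eta=s/2$.
\end{proof}

\subsection{Orders of contact}

\begin{lemma}\label{lem:contact}
Suppose $k_\Omega(z;v)\ge c\,\delta(z)^{-\gamma}|v|$ with $\gamma>0$.
\begin{enumerate}
\item If $\partial\Omega$ is $C^\infty$, its D'Angelo type is at most $1/\gamma$.
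\item If $\gamma>1/r$, then $\Omega$ is strongly pseudoconvex.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be a holomorphic germ with $\psi(0)=\xi\in\partial\Omega$. Suppose $\psi-\xi$ vanishes to order exactly $\nu$ and $|\rho\circ\psi|\le C|\zeta|^N$. For a large constant $A$ and small $s$, the map $f(\zeta)=\psi(s\zeta)+As^Nn_\xi$ sends $\Db$ into $\Omega$, and $\delta\circ f\le Cs^N$. Therefore
\[
4/3\ge k_\Omega\big(f(1/2);f'(1/2)\big)\ge cs^{\nu-N\gamma}.
\]
Letting $s\to0$ gives $N/\nu\le1/\gamma$. This proves (1).

For (2), suppose $v\ne0$ is a null vector of the Levi form at $\xi$. Set $\psi(\zeta)=\xi+\zeta v+(a_2\zeta^2+a_3\zeta^3)n_\xi$. The quadratic part of $\rho\circ\psi$ is harmonic, and we choose $a_2$ to cancel it. If $r\le3$, then $\rho\circ\psi=O(|\zeta|^r)$.

If $r>3$, then $\rho\circ\psi=P+O(|\zeta|^r)$ with $P$ a homogeneous cubic. Since $\rho$ is $C^3$, inequality~\eqref{eq:levi} holds on both sides of $\partial\Omega$ up to an error $C|\rho||X|^2$. Thus $\Delta(\rho\circ\psi)\ge-C|\zeta|^2$. So the linear function $\Delta P$ is non-negative, hence zero, and we can choose $a_3$ to cancel $P$.

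In both cases we may take $\nu=1$ and $N=r$, so $\gamma\le1/r$.
\end{proof}

\section{Translating discs}

In this section $\Omega$ is bounded with $C^{2,\alpha}$ boundary, and $F$ is a complete Finsler metric satisfying (P1). In particular
\begin{equation}\label{eq:trivial}
c|v|\le F(z;v)\le C|v|/\delta(z).
\end{equation}

Fix $\xi\in\partial\Omega$ and write $n=n_\xi$. Let $\beta(z)=-2\partial\rho_z(n)$, so that $\beta(\xi)=1$ and
\begin{equation}\label{eq:taylor}
\rho(z+wn)=\rho(z)-\Real\big(w\beta(z)\big)+O(|w|^2)
\end{equation}
near $\xi$. Choose $r_0\le r_{1/2}$, independent of $\xi$, so that $|\beta-1|\le1/4$ on $\Bb(\xi;r_0)$. There $\theta=\arg\beta$ is bounded in $C^{1,\alpha}$, and $|\theta|\le\pi/8$. For $v\in\Cb^d$ and $w\in\Cb$ define
\[
\ell(v)=-2i\,\partial\theta_\xi(v),\qquad p(w)=\xi+wn,\qquad V(w)=v+w\ell(v)n.
\]
Finally let $\kappa=\alpha/4$.

\begin{proposition}\label{prop:translate}
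There are $t_0,C>0$, independent of $\xi$ and $v$, such that if $0<t\le t_0$, $\Real w\ge t$, and $|w|\le2t^{1-\kappa}$, then
\[
F\big(p(t+w);V(t+w)\big)\le CF\big(p(t);V(t)\big).
\]
\end{proposition}

\begin{proof}
We may assume that $F(p(t);V(t))=1$, so $|v|\le C$. By (P1) and the Cauchy estimates there are a uniform $c_0>0$ and a holomorphic map
\[
f:2\Db\to\Omega\cap\Bb(\xi;r_0/2),\qquad f(0)=p(t),\quad f'(0)=c_0V(t).
\]
The function $\theta\circ f$ is uniformly bounded in $C^{1,\alpha}(\overline\Db)$. Let $\omega$ be holomorphic on $\Db$ and continuous on $\overline\Db$, with $\Imag\omega=-\theta\circ f$ on $\partial\Db$ and $\Real\omega(0)=0$. By Privalov's theorem, $|\omega|\le C$. Define
\[
q=e^\omega\cdot\beta\circ f,\qquad f_\nu=f+\nu e^\omega n\quad(\nu\in\Cb).
\]
Then $c\le|q|\le C$, and $q>0$ on $\partial\Db$. The function $\varphi=\Imag\omega+\theta\circ f$ is an argument of $q$, and $|\varphi|\le\pi/4$.

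\medskip\noindent\textbf{Claim 1:} For a large uniform $A$, we have $f_\nu(\overline\Db)\subset\Omega$ whenever $\Real\nu\ge A|\nu|^2$.
\medskip

These $\nu$ form a closed disc $\Sigma$ of diameter $1/A$ containing $0$. For large $A$, all the discs $f_\nu(\overline\Db)$ lie in $\Bb(\xi;r_0)$, and on $\partial\Db$ equation~\eqref{eq:taylor} gives
\[
\rho\circ f_\nu\le\rho\circ f-c\Real\nu+C|\nu|^2\le\rho\circ f<0.
\]
If $f_\nu(\overline\Db)\subset\Omega$, then $\delta\circ f_\nu\ge\min_{\partial\Db}\delta\circ f$ on $\overline\Db$, because $-\log\delta$ is plurisubharmonic. So the set of such $\nu$ is open and closed in $\Sigma$. It contains $0$, which proves the claim.

\medskip\noindent\textbf{Claim 2:} $e^{\omega(0)}=1+O(t^{1/2})$ and $\omega'(0)=c_0\ell(v)+O(t^\kappa)$.
\medskip

For $0<y\le1/(2A)$ the points $\nu=2Ay^2\pm iy$ lie in $\Sigma$. Claim 1 and~\eqref{eq:taylor} then give
\[
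y\,|\Imag q|\le\delta\circ f+Cy^2\quad\text{on }\Db.
\]
At each point take $y$ to be a small fixed multiple of $(\delta\circ f)^{1/2}$. This yields $|\varphi|\le C(\delta\circ f)^{1/2}$.

By Lemma~\ref{lem:DF}, $(\delta\circ f)^{1/2}$ is comparable to a superharmonic function. Hence $|\varphi(0)|$, and the mean of $|\varphi|$ on each circle $|\zeta|=s<1$, are at most $Ct^{1/2}$. Since $\theta(p(t))=O(t)$ and $\Real\omega(0)=0$, the first assertion follows.

Next, $\varphi$ is uniformly bounded in $C^{1,\alpha}(\frac12\Db)$, so
\[
\frac1{2\pi}\int_0^{2\pi}\varphi(se^{ix})e^{-ix}\,dx=s\,\varphi_\zeta(0)+O(s^{1+\alpha}).
\]
Taking $s=t^{1/4}$ gives $\varphi_\zeta(0)=O(t^\kappa)$. On the other hand,
\[
2i\varphi_\zeta(0)=\omega'(0)+2i\,\partial\theta_{p(t)}(f'(0))=\omega'(0)-c_0\ell(v)+O(t^\alpha).
\]
This proves Claim 2.

\medskip
Now let $w$ be as in the statement and put $\nu=we^{-\omega(0)}$. Since $\kappa\le1/4$, for small $t$ we have
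\[
\Real\nu\ge t-Ct^{3/2-\kappa}\ge t/2\ge A|\nu|^2.
\]
So $f_\nu$ is a disc in $\Omega$. It satisfies $f_\nu(0)=p(t+w)$ and
\[
f_\nu'(0)=c_0V(t)+w\,\omega'(0)n=c_0V(t+w)+O(t)\,n.
\]
By (P1), $F(p(t+w);f_\nu'(0))\le C$. Also $\delta(p(t+w))\ge t$, so $F(p(t+w);n)\le C/t$. The second part of (P1) finishes the proof.
\end{proof}

\section{The proof of Theorem~\ref{thm:general}}\label{sec:general}

Let $F$ be a $(b,L)$-pinched metric on $\Omega$.

\subsection{Lengths of curves}

Call $\mu>0$ a \emph{length exponent} if there are $\epsilon_0\in(0,e^{-e})$ and $C>0$ with the following property. Every curve from $x$ to $y$ which lies in $\Omega\cap\{\delta<\epsilon_0\}$ and has Euclidean diameter at most $\epsilon_0$ has $F$-length at least
\[
\mu\log\frac{\delta(x)}{\delta(y)}-C\log\log\frac1{\delta(x)}.
\]
For $0<S\le L$ define
\[
\Theta(S)=\frac1S\log\frac{G(S)}{G(2S+2S/L)-G(3S)}>0,
\]
so that $\Theta(L)=1/\mu_L$.

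\begin{lemma}\label{lem:length}
Let $0<\eta<1$ and $0<S\le L$. Suppose $B_F(z;3S)\subset\Bb(z;r_\eta/2)$ for all $z$ sufficiently near $\partial\Omega$. Then $\eta/\Theta(S)$ is a length exponent.
\end{lemma}

\begin{proof}
Take $\epsilon_0<r_\eta/4$ small and a curve as above, of length $\Lambda$. Let $\xi\in\partial\Omega$ be closest to $x$, and let $u$ be given by Lemma~\ref{lem:DF}. Then $u$ is defined near $B_F(z;3S)$ for each $z$ on the curve. Write $m(z,s)=\min_{B_F(z;s)}u$.

By~\eqref{eq:trivial}, we have $\delta\ge\delta(x)/2$ on $B_F(x;s_0)$ when $s_0=c\,\delta(x)$. So (P3) with $s=S$ gives
\[
m(x,S)\ge\frac{c\,\delta(x)^\eta}{\log(1/\delta(x))}.
\]
If $z,z'$ are points of the curve at distance at most $S$, then (P3) with $s_0=S$ and $s=2S$ gives
\[
m(z',S)\ge m(z,2S)\ge e^{-S\Theta(S)}m(z,S).
\]
Cutting the curve into at most $1+\Lambda/S$ such steps, we obtain
\[
C\delta(y)^\eta\ge m(y,S)\ge e^{-(\Lambda+S)\Theta(S)}m(x,S).
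\]
Now take logarithms.
\end{proof}

\subsection{Growth along normal lines}

\begin{proposition}\label{prop:growth}
If $\mu$ is a length exponent and $0<\gamma<b\mu^2$, then $F(z;v)\ge c\,\delta(z)^{-\gamma}|v|$.
\end{proposition}

\begin{proof}
Fix $\xi\in\partial\Omega$ and $v\ne0$. With the notation of the previous section, put $E(w)=\log F(p(w);V(w))$. For small $t$ let
\[
T=t^{1-\kappa/2},\qquad R=t^{1-\kappa},\qquad D=\{\zeta:\Real\zeta>0,\ |\zeta|<R\}.
\]
As $t\to0$, both $T/t$ and $R/T$ tend to infinity. Also $R^2=o(t)$, so $\delta(p(2t+\zeta))$ is comparable to $2t+\Real\zeta$ on $\overline D$.

Apply (P2), on a neighborhood of $\overline D$, to $p(2t+\zeta)$ and $V(2t+\zeta)$. The resulting function $U$ satisfies $U\le E(t)+C$ on $\overline D$, by Proposition~\ref{prop:translate}. The Green function of $D$ with pole at $T$ is
\[
\Gamma(\zeta)=\frac1{2\pi}\log\left|\frac{\zeta+T}{\zeta-T}\right|-\frac1{2\pi}\log\left|\frac{R^2+T\zeta}{R^2-T\zeta}\right|.
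\]
So the Riesz representation of $U$ at $T$ gives
\begin{equation}\label{eq:riesz}
E(2t+T)\le E(t)+C-b\iint_D\Gamma(s+iy)\,F\big(p(2t+s+iy);n\big)^2\,ds\,dy.
\end{equation}

Fix a large $N$ and consider the rectangle $t\le s\le T/N$, $|y|\le NT$. It lies in $D$ for small $t$. On it the first term of $\Gamma$ is at least $\frac1{4\pi}\log\big(1+\frac{4sT}{T^2+y^2}\big)$, and the second is $O(sT/R^2)$. Hence for small $t$,
\[
\Gamma(s+iy)\ge\Big(1-\frac3N\Big)\frac{sT}{\pi(T^2+y^2)}.
\]
Since $\log(T/t)=\frac\kappa2\log(1/t)$ and $\mu$ is a length exponent,
\[
\int_t^{T/N}F\big(p(2t+s+iy);n\big)\,ds\ge(\mu-o(1))\log(T/t),
\]
uniformly in $y$ and $\xi$ as $t\to0$. By the Cauchy--Schwarz inequality,
\[
\int_t^{T/N}sF\big(p(2t+s+iy);n\big)^2\,ds\ge(\mu^2-o(1))\log(T/t).
\]
Thus the double integral in~\eqref{eq:riesz} is at least
\[
\Big(1-\frac3N\Big)\frac{2\arctan N}\pi\,(\mu^2-o(1))\log(T/t).
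\]
Choosing $N$ large, we find a small $t_1>0$, independent of $\xi$ and $v$, with
\[
E(t)+\gamma\log t\ \ge\ E(2t+T)+\gamma\log(2t+T)\qquad(0<t\le t_1).
\]

Iterate $t\mapsto2t+t^{1-\kappa/2}$ until the value first exceeds $t_1$, and then apply~\eqref{eq:trivial}. This gives $F(p(t);V(t))\ge ct^{-\gamma}|v|$. For small $t$, the linear map $v\mapsto V(t)$ is uniformly close to the identity. Every $z$ near $\partial\Omega$ equals $\xi+\delta(z)n_\xi$ for some $\xi$. So the estimate holds near $\partial\Omega$, and elsewhere it follows from~\eqref{eq:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By~\eqref{eq:trivial}, Lemma~\ref{lem:length} applies with $\eta=1/2$ and $S$ small. So some length exponent exists, and Proposition~\ref{prop:growth} gives $F(z;v)\ge c\,\delta(z)^{-\gamma_0}|v|$ for some $\gamma_0>0$.

By completeness, $B_F(z;3L)$ leaves every compact set as $z\to\partial\Omega$. By the estimate just proved, its Euclidean diameter therefore tends to zero. So Lemma~\ref{lem:length} applies with $S=L$ and any $\eta<1$, and every $\mu\in(0,\mu_L)$ is a length exponent. A second application of Proposition~\ref{prop:growth}, together with (P1), proves the theorem.
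\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:type}}\label{sec:kahler}

\subsection{K\"ahler metrics are pinched}

The next lemma is a form of G.~Liu's three circle theorem~\cite{L16}.

\begin{lemma}\label{lem:three}
Let $F$ be the norm of a complete K\"ahler metric with $H\ge-1$ on $B_F(z;t)$. Let $u>0$ be $C^2$ and plurisuperharmonic near this ball. Then for $0<s_0\le s<t$,
\[
\min_{B_F(z;s)}u\ge\frac{G(s)-G(t)}{G(s_0)-G(t)}\min_{B_F(z;s_0)}u.
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the distance from $z$, and fix $a>1$. Let $\chi(x)=c_1G(ax)+c_2$ have the values $\min_{B_F(z;s_0)}u$ at $s_0$ and $0$ at $t$. It suffices to show that $u\ge\chi(\varrho)$ where $s_0\le\varrho\le t$, and then let $a\to1$.

If this fails, $u-\chi(\varrho)$ has a local minimum at a point $y$ with $x=\varrho(y)\in(s_0,t)$. Let $\sigma:[0,x]\to\Omega$ be a minimizing geodesic from $z$ to $y$, and let $e=\sigma'(x)$. Then $\varrho(\exp_y\epsilon e)\le x+\epsilon$ for small real $\epsilon$. The second variation formula for the field $\frac{\sinh(\cdot)}{\sinh x}J\sigma'$, together with $H\ge-1$, gives
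\[
\varrho(\exp_y\epsilon Je)\le x+\tfrac12\epsilon^2\coth x+o(\epsilon^2).
\]
Since $\chi$ is decreasing and the metric is K\"ahler,
\begin{align*}
4\Lc u(e)=\nabla^2u(e,e)+\nabla^2u(Je,Je)&\ge\chi''(x)+\chi'(x)\coth x\\
&=-\chi'(x)\,(a\coth ax-\coth x)>0.
\end{align*}
This contradicts $\Lc u\le0$.
\end{proof}

\begin{proposition}\label{prop:kahler}
Let $g$ be a complete K\"ahler metric on a bounded domain $\Omega$, with $H_g\ge-1$ and $\Bis_g\le-b<0$ outside a compact set $K$. Then $F=\norm\cdot_g$ is $(b,L)$-pinched for every $L\ge3$.
\end{proposition}

\begin{proof}
Choose $W$ so that $B_F(z;3L)$ misses $K$ for all $z\in W$. Lemma~\ref{lem:three} gives (P3). Curvature decreases in holomorphic subbundles, so for $\psi$ with values outside $K$,
\begin{equation}\label{eq:griffiths}
\Delta\log\norm V_g\ge-\Bis_g(\psi',V)\norm{\psi'}_g^2\ge b\norm{\psi'}_g^2.
\end{equation}
This gives (P2).

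For (P1), let $f$ map a neighborhood of $\overline\Db$ holomorphically into $\Omega$, and let $\zeta_0$ maximize $(1-|\zeta|^2)\norm{f'(\zeta)}_g$ on $\overline\Db$. If $f(\zeta_0)\in K$, the Cauchy estimates bound the maximum. Otherwise~\eqref{eq:griffiths} with $V=f'$ bounds it by $2/\sqrt b$. Thus $F\le Ck_\Omega$.

For the reverse inequality we argue as Wu and Yau do. Since $H_g$ is bounded, so is the curvature tensor. By Shi's theorem~\cite{S97}, $g$ is bi-Lipschitz to a complete K\"ahler metric whose curvature tensor has bounded covariant derivatives of every order. By~\cite[Theorem 9]{WY}, there are then $s,C>0$ such that each $z\in\Omega$ is the center of a holomorphic map $\phi:s\Bb\to\Omega$ with $C^{-1}|X|\le\norm{d\phi(X)}_g\le C|X|$. Hence $k_\Omega\le CF$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}, except for sharpness]
Apply Proposition~\ref{prop:kahler} and Theorem~\ref{thm:general} with $L$ large. Then apply Lemma~\ref{lem:contact}(1) and let $\gamma\to b$.
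\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We use a classical averaging identity. For $g$-unit vectors $v,w$ and $X=v+e^{ix}w$, the mean over $x$ of $H_g(X)\norm X_g^4$ equals $H_g(v)+H_g(w)+4\Bis_g(v,w)$. The mean of $\norm X_g^4$ is at least $4$. Hence, for $\lambda>0$,
\begin{equation}\label{eq:berger}
-1\le H_g\le-\lambda\quad\Longrightarrow\quad\Bis_g\le-(\lambda-\tfrac12).
\end{equation}
So $b=\lambda-\frac12>1/r$ satisfies the hypothesis of Theorem~\ref{thm:type}. Now Lemma~\ref{lem:contact}(2) applies.
\end{proof}

\subsection{Sharpness}

For $r>2$ consider the convex domain
\[
E_r=\{(z,w)\in\Cb^{d-1}\times\Cb:|z|^2+|w|^r<1\}.
\]
It is not strongly pseudoconvex. Its boundary is of class $\Cc^r$ when $r\le4$, and is real analytic of type $r$ when $r$ is an even integer. In view of~\eqref{eq:berger}, the next result completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:type}.

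\begin{proposition}
$E_r$ has a complete K\"ahler metric with $-1\le H\le-(\frac12+\frac1r)$.
\end{proposition}

\begin{proof}
We use Calabi's ansatz. Put $\mu=2/r$, and let $g=(\Phi_{j\bar k})$, where
\[
\Phi=\Phi_1+\Phi_2,\qquad\Phi_1=-\log(1-|z|^2),\qquad\Phi_2=-\log\Big(1-\frac{|w|^2}{(1-|z|^2)^\mu}\Big).
\]
An automorphism $\chi$ of the ball in $\Cb^{d-1}$ satisfies $1-|\chi(z)|^2=|a(z)|^2(1-|z|^2)$ with $a$ holomorphic and nowhere zero. The automorphism $(\chi(z),a(z)^\mu w)$ of $E_r$ preserves $\Phi_2$ and $g$. So it suffices to compute at $z=0$. The form $g$ is positive at the origin, so by continuity we may also assume $w\ne0$.

Use $\log w$ as a coordinate, and put
\[
s=\log|w|^2,\quad f(s)=-\log(1-e^s),\quad\tau=f',\quad\varphi=f''=\tau(1+\tau),\quad Q=1+\mu\tau.
\]
Then
\[
\Phi=f+Q|z|^2+\tfrac12(Q+\mu^2\varphi)|z|^4+O(|z|^6).
\]
A vector $X=(X_1,X_2)$ at $z=0$ has squared length $x+y$, where $x=Q|X_1|^2$ and $y=\varphi|X_2|^2$. Suppose $x+y=1$. The coordinate formula for the curvature gives
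\[
-\frac{H_g(X)}2=\Big(\varphi''-\frac{\varphi'^2}\varphi\Big)|X_2|^4+4\Big(Q''-\frac{Q'^2}Q\Big)|X_1|^2|X_2|^2+2(Q+\mu^2\varphi)|X_1|^4.
\]
With $q=1/Q\in(0,1)$ one has
\[
\varphi''-\frac{\varphi'^2}\varphi=2\varphi^2,\qquad\frac{Q''-Q'^2/Q}{Q\varphi}=1-(1-\mu)q^2,\qquad\frac{Q+\mu^2\varphi}{Q^2}=1-(1-\mu)q(1-q).
\]
Therefore
\[
-\frac{H_g(X)}2=2-(1-\mu)\big(2q(1-q)x^2+4q^2xy\big).
\]
The last bracket lies between $0$ and $2q(1-q)+q^2\le1$. So $-4\le H_g\le-2(1+\mu)$, and $4g$ has the required pinching.

Finally, $\Phi_2$ is plurisubharmonic, so $g$ dominates the complex Hessian of $\Phi_1$ and $\norm{\partial\Phi_1}_g\le1$. Also $\norm{\partial\Phi_2}_g^2=\tau^2/\varphi\le1$. Thus $\Phi$ is a Lipschitz exhaustion, and $g$ is complete.
\end{proof}

\section{The proof of Theorem~\ref{thm:squeezing}}\label{sec:squeezing}

\begin{proposition}\label{prop:fridman}
Let $0<b<1/2$ and $L\ge3$. There is $R=R(b,L)$ such that if $\Omega\subset\Cb^d$ is bounded and $h_\Omega>\tanh R$ outside a compact set, then $F=2k_\Omega$ is $(b,L)$-pinched.
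\end{proposition}

\begin{proof}
Put $\sigma=\coth(R/2)$ and $\eta=17\log\sigma$. Choose $R>2L$ so large that $\sigma\le1+1/L$ and $\eta\le\frac12-b$. Let $W$ be the complement of the compact set. For $q\in W$ choose an embedding $\phi_q:\Bb\to\Omega$, centered at $q$, which covers the open Kobayashi ball of radius $R$ about $q$. Let $F_q$ be the push-forward of $2k_\Bb$.

If $K_\Omega(q,z)<R/2$, then any holomorphic disc in $\Omega$ centered at $z$ maps $\sigma^{-1}\Db$ into $\phi_q(\Bb)$. Hence
\begin{equation}\label{eq:compare}
F\le F_q\le\sigma F\quad\text{where }K_\Omega(q,\cdot)<R/2.
\end{equation}
Integrating along curves gives
\[
B_{F_q}(q;s)\subset B_F(q;s)\subset B_{F_q}(q;\sigma s)\qquad(s\le2L).
\]
So the balls $B_F(q;2L)$ with $q\in W$ are compact. It follows that $K_\Omega$ is complete, hence proper, and $k_\Omega$ is continuous. Now~\eqref{eq:compare} gives (P1). The inclusions of balls, with Lemma~\ref{lem:three} applied to $F_q$, give (P3).

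To prove (P2), let $\psi$ and $V$ be given. On the open set $D_q=\psi^{-1}(\phi_q(\frac12\Bb))$ define
\[
x_q=\phi_q^{-1}\circ\psi,\qquad U_q=\log F_q(\psi;V)-\eta|x_q|^2.
\]
Since $\Delta|x_q|^2=4|x_q'|^2\le F_q(\psi;\psi')^2$, inequalities~\eqref{eq:griffiths} and~\eqref{eq:compare} give
\begin{equation}\label{eq:Uq}
\Delta U_q\ge(\tfrac12-\eta)F_q(\psi;\psi')^2\ge bF(\psi;\psi')^2.
\end{equation}
Let $U(\zeta)=\sup\{U_q(\zeta):q\in W,\ \zeta\in D_q\}$. By~\eqref{eq:compare} and the choice $q=\psi(\zeta)$,
\[
\log F(\psi;V)\le U\le\log F(\psi;V)+\log\sigma.
\]
By the choice of $\eta$, terms with $|x_q(\zeta)|\ge1/4$ are less than $\log F(\psi;V)$. They do not affect the supremum.

Moreover $2|x_q'|\le\sigma F(\psi;\psi')$ on $D_q$. So each point of $D$ lies in a disc $D'$ such that $D'\subset D_q$ whenever $|x_q|<1/4$ somewhere on $D'$. On $D'$, then, $U$ is the supremum of a locally bounded family of functions satisfying~\eqref{eq:Uq} on all of $D'$. Subtract a Newtonian potential of the right-hand side to make these functions subharmonic. It follows that the upper semicontinuous regularization of $U$ satisfies the same inequality, which proves (P2).
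\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:squeezing}]
Choose $b<1/2$ and $L$ with $b\mu_L^2>1/(2+\alpha)$, and take $0<\epsilon<1-\tanh R(b,L)$. None of these choices involves $d$. Now apply Proposition~\ref{prop:fridman}, Theorem~\ref{thm:general}, and Lemma~\ref{lem:contact}(2).
\end{proof}

\begin{remark}\label{rmk:intrinsic}
The general theorem of~\cite{Z18} concerns an upper semicontinuous, biholomorphically invariant function $f$ on pointed convex domains containing no complex line. It is assumed that $f(\Omega,\cdot)\ge f(\Bb,0)$ forces $\Omega$ to be biholomorphic to $\Bb$. The continuous version there reduces to this one on replacing $f$ by $-|f-f(\Bb,0)|$.

Suppose $f(\Omega_j,\cdot)\ge f(\Bb,0)-1/j$ on the Kobayashi ball of radius $j$ about $x_j$. By Frankel's compactness theorem (see~\cite[Section 2]{Z18}), after affine maps a subsequence of $(\Omega_j,x_j)$ converges to some $(\Omega,x)$, and the Kobayashi distances converge locally uniformly. Then $f(\Omega,\cdot)\ge f(\Bb,0)$, so there is a biholomorphism $\phi:(\Bb,0)\to(\Omega,x)$. The maps $\phi(s\,\cdot)+x_j-x$, for $s<1$, show that $h_{\Omega_j}(x_j)\to1$ along the subsequence. So the hypothesis of that theorem, with a small enough constant, implies the hypothesis of Theorem~\ref{thm:squeezing}.
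\end{remark}

\section{The proof of Theorem~\ref{thm:C2}}\label{sec:C2}

Such a metric forces pseudoconvexity and finite type, by Proposition~\ref{prop:kahler} and Theorem~\ref{thm:type}. For the converse, let $\Omega\subset\Cb^2$ be a smoothly bounded pseudoconvex domain of finite type. We construct a K\"ahler potential by summing over dyadic scales.

\subsection{Positivity on 2-jets}

For a real function $u$ near $0\in\Cb^2$, let $\Jc(u)$ be the Hermitian form $P\mapsto P\overline Pu(0)$ on the space of operators $P=\sum_{1\le|a|\le2}c_a\partial_z^a$. This form is linear in $u$. If $c\le\Jc(u)\le C$, then $g=(u_{j\bar k})$ is positive at $0$, and the coordinate formula for the curvature can be written as
\begin{equation}\label{eq:schur}
-\tfrac12\Bis_g(X,Y)\norm X_g^2\norm Y_g^2=\min_Z\Jc(u)(\partial_X\partial_Y-\partial_Z).
\end{equation}
So $\Bis_g$ at $0$ lies between two negative constants depending only on $c$ and $C$.

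\begin{lemma}\label{lem:jets}
Suppose $\Lc\psi(X)\ge c|X|^2$ at $0$, and the derivatives of $\psi$ at $0$ of orders $1$ to $4$ are bounded by $C$. Then $\Jc(e^{N\psi})\ge c'N^{-4}e^{N\psi(0)}$ for $N\ge N_0$, where $c'>0$ and $N_0$ depend only on $c$ and $C$.
\end{lemma}

\begin{proof}
Write $\psi=\psi(0)+2\Real h+\psi_1$. Here $h$ is a holomorphic polynomial of degree at most two with $h(0)=0$, and $\psi_1$ has no pure terms of degree at most two.

Given $P$, define $P'$ by $P'f(0)=P(e^{Nh}f)(0)$. Write $P'=P_0+P_1+P_2$, with $P_j$ homogeneous of order $j$. Then $|P|\le CN^2|P'|$. Let $\Lambda(z)=\Lc\psi_0(z)$ be the Levi form of $\psi$ at $0$. Expanding $e^{N\psi_1}$ gives
\begin{align*}
e^{-N\psi(0)}\Jc(e^{N\psi})(P)&=|P_0|^2+N\Jc(\psi_1)(P_1+P_2)+\tfrac12N^2\Jc(\Lambda^2)(P_2)\\
&\ge|P_0|^2+N\big(c|P_1|^2-C|P_1||P_2|-C|P_2|^2\big)+cN^2|P_2|^2.
\end{align*}
For large $N$ this is at least $|P'|^2$.
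\end{proof}

\subsection{Catlin's weights}

We use the following results of Catlin~\cite[Section 1 and Theorem 3.1]{C89}. Each boundary point, of type $m$ say, has a neighborhood $\mathcal U$ with the following properties.

For $z\in\mathcal U$ there is a polynomial automorphism $\Phi_z$ of $\Cb^2$ with $\Phi_z(0)=z$. It and its inverse have uniformly bounded degrees and coefficients, and
\[
\rho\circ\Phi_z(\zeta)=\rho(z)+\Real\zeta_2+P_z(\zeta_1)+O(|\zeta_1|^{m+1}+|\zeta_2||\zeta|).
\]
Here $P_z$ is a real polynomial of degree at most $m$ without harmonic terms. If $A_l(z)$ is the largest modulus of its coefficients of degree $l$, then $\max_lA_l(z)\ge c$. Put
\[
\tau(z,\epsilon)=\min_{2\le l\le m}\big(\epsilon/A_l(z)\big)^{1/l},\qquad\phi_{z,\epsilon}(x)=\Phi_z\big(\tau(z,\epsilon)x_1,\epsilon x_2\big).
\]
For small $\epsilon$ there is a smooth function $\lambda_\epsilon$ on $\mathcal U\cap\{-\epsilon<\rho<0\}$ such that at each point $z$ of this set:
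\begin{enumerate}
\item[($*$)] $|\lambda_\epsilon(z)|\le1$, the Levi form of $\lambda_\epsilon\circ\phi_{z,\epsilon}$ at $0$ is at least $c$, and its derivatives at $0$ of order at most four are bounded by $C$.
\end{enumerate}

Cover $\partial\Omega$ by finitely many such neighborhoods. To patch the weights we must compare their charts.

\begin{lemma}\label{lem:charts}
If $\phi_{z,\epsilon}$ and $\phi'_{z,\epsilon}$ come from two of these neighborhoods, then $\phi_{z,\epsilon}^{-1}\circ\phi'_{z,\epsilon}$ is uniformly bounded on $\frac12\Db^2$ for small $\epsilon$.
\end{lemma}

\begin{proof}
Let $\Psi=\Phi_z^{-1}\circ\Phi_z'$, $\sigma=\tau'(z,\epsilon)$, and $M=\max_lA_l(z)\sigma^l\ge c\sigma^m$. The differential $d\Psi_0$ preserves the $\zeta_1$-axis. So $\Psi_1(\zeta_1,0)=a\zeta_1+O(|\zeta_1|^2)$ with $c\le|a|\le C$.

Put $B(x)=\Psi_2(\sigma x,0)$ for $x\in\Db$. Comparing the two expansions of $\rho$ gives
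\[
\Real B(x)+P_z(a\sigma x)=O\big(\epsilon+\sigma M+\sigma|B(x)|\big).
\]
In $L^2(\Db)$ we have $\norm B=\sqrt2\norm{\Real B}$, since $B(0)=0$. The polynomial $P_z(a\sigma x)$ has norm comparable to $M$. It lies in a fixed finite-dimensional space which meets the closed subspace of harmonic functions only in $0$. So the left side has norm at least $c(\norm B+M)$.

Since $\sigma\to0$ with $\epsilon$, we get $\norm B+M\le C\epsilon$. Thus $\sigma\le C\tau(z,\epsilon)$, and $|B|\le C\epsilon$ on $\frac12\Db$. On $\frac12\Db^2$ it follows that $\Psi_1(\sigma x_1,\epsilon x_2)=O(\tau(z,\epsilon))$ and $\Psi_2(\sigma x_1,\epsilon x_2)=O(\epsilon)$.
\end{proof}

From now on let $m$ be the largest type, and for each $z$ near $\partial\Omega$ fix one of the neighborhoods containing it. The derivatives of $\phi_{z,\epsilon}$ at $0$ of orders $1$ to $4$ are $O(\epsilon^{1/m})$. So, by Lemma~\ref{lem:charts} and the Cauchy estimates, a fixed partition of unity combines the local weights into one function $\lambda_\epsilon$ satisfying ($*$) throughout $\{-\epsilon<\rho<0\}$.

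The expansion of $\rho$ shows that the derivatives at $0$ of $\epsilon^{-1}\rho\circ\phi_{z,\epsilon}$ of order at most four are bounded. By~\eqref{eq:levi}, its Levi form at $0$ is at least $-C\epsilon^{1/m}$. Hence for small $\epsilon$ the function
\[
\psi_\epsilon=\lambda_\epsilon+12\rho/\epsilon+4
\]
satisfies the hypotheses of Lemma~\ref{lem:jets} uniformly in the charts $\phi_{z,\epsilon}$. Note that $\psi_\epsilon\le5$ everywhere, that $\psi_\epsilon\ge0$ where $\rho\ge-\epsilon/4$, and that $\psi_\epsilon\le-1$ where $\rho\le-\epsilon/2$.

\subsection{The potential}

Let $\chi$ be smooth, equal to $1$ on $[-\frac12,0]$ and to $0$ on $(-\infty,-\frac34]$. For large $N$ and $j_0$ define
\[
u_\epsilon=\chi(\rho/\epsilon)e^{N\psi_\epsilon},\qquad u=\sum_{j\ge j_0}u_{2^{-j}}.
\]
Each term is extended by zero, and the sum is locally finite on $\Omega$.

Let $z$ be close to $\partial\Omega$, and let $\epsilon$ be the power of two with $\epsilon/2\le\delta(z)<\epsilon$. We estimate $\Jc$ of each term in the chart $\phi_{z,\epsilon}$. For $k\ge0$, this chart is $\phi_{z,2^k\epsilon}$ composed with a diagonal matrix with entries in $[2^{-k},2^{-k/m}]$.
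\begin{enumerate}
\item The terms at scales smaller than $\epsilon$ vanish near $z$.
\item Since $\psi_\epsilon(z)\le-1$, the form of $u_\epsilon$ has norm at most $CN^4e^{-N}$.
\item For $k\ge1$, the cutoff in $u_{2^k\epsilon}$ equals $1$ near $z$. Its form is non-negative by Lemma~\ref{lem:jets}, and has norm at most $C(N)2^{-2k/m}$.
\item Since $\psi_{4\epsilon}(z)\ge0$, the form of $u_{4\epsilon}$ is at least $cN^{-4}$.
\end{enumerate}
Fixing $N$ large, we obtain $c\le\Jc(u\circ\phi_{z,\epsilon})\le C$ for all $z$ outside a compact set $K$.

The function $e^{|z|^2}=\sum_a|z^a|^2/a!$ has positive definite $\Jc$ in every holomorphic chart, and this form is bounded in the charts $\phi_{z,\epsilon}$. For large $A$, the potential $u+Ae^{|z|^2}$ therefore has positive definite $\Jc$ at each point of $K$, and it still satisfies two-sided bounds outside $K$. By~\eqref{eq:schur}, it defines a K\"ahler metric $g$ with negatively pinched bisectional curvature on $\Omega$.

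In the chart $\phi_{z,\epsilon}$, the metric $g$ is uniformly Euclidean at $0$ and $|d\rho|\le C\epsilon\le2C\delta(z)$. So $\log\delta$ is $g$-Lipschitz near $\partial\Omega$, and $g$ is complete. This proves Theorem~\ref{thm:C2}.\qed

\begin{remark}\label{rmk:C3}
The obstruction for $d\ge3$ is that of Forn{\ae}ss and Rong~\cite{FR}. Consider the Herbort-type domain
\[
\Omega=\Big\{|z_1|^2+|z_2z_3|^2+|z_2|^6+|z_3|^6+\sum_{j\ge4}|z_j|^2<1\Big\}.
\]
It is bounded, pseudoconvex, and real analytic, hence of finite type~\cite{DF78}. At $p=(\sqrt{1-t},0,\dots,0)$, linear discs give $k_\Omega(p;e_j)\le t^{-1/6}$ for $j=2,3$.

If $f$ is a disc in $\Omega$ with $f(0)=p$ and $f'(0)=a(e_2+e_3)$, then Parseval's identity for $(f_1,f_2f_3)$ gives $1-t+|a|^4\le1$. So $k_\Omega(p;e_2+e_3)\ge t^{-1/4}$, and no metric satisfies (P1). By Proposition~\ref{prop:kahler}, $\Omega$ has no complete K\"ahler metric with negatively pinched bisectional curvature near its boundary.
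\end{remark}

\end{document}
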